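\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage{microtype}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\title[Non-rigidity of Diophantine translations]
{Counterexamples to the rigidity of Diophantine translations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Diophantine translation of the torus $\T^d$, $d\geq 2$, we construct volume-preserving $C^\infty$ diffeomorphisms which are $C^0$ conjugate to it, but not $C^1$ conjugate. The conjugacy is not even H\"older continuous. This disproves a conjecture of R.~Krikorian, which was left open by the counterexamples of G.~Forni and A.~Kanigowski to a conjecture of K.~Khanin. The construction also gives non-rigid Diophantine linear flows and, for every Diophantine angle, a $C^\infty$ pseudo-rotation of the disc which is not $C^1$ conjugate to a rotation. The latter answers a question of M.~Herman in the negative.
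\end{abstract}

\maketitle

\section{Introduction}

A smooth dynamical system is {\it geometrically rigid} when its topological conjugacy class determines its differentiable conjugacy class. The basic example is due to M.~Herman \cite{He79} and J.-C.~Yoccoz \cite{Yoc84}: a homeomorphism which conjugates a Diophantine rotation of the circle to a $C^\infty$ diffeomorphism is itself a $C^\infty$ diffeomorphism.

Let $R_\omega(z)=z+\omega$ be a translation of $\T^d=\R^d/\Z^d$, and let $\Vert\cdot\Vert_\Z$ denote the distance to the integer lattice. The vector $\omega\in\R^d$ is {\it Diophantine} if there are $\gamma,\tau>0$ such that $\Vert k\cdot\omega\Vert_\Z\geq\gamma|k|^{-\tau}$ for all $k\in\Z^d\setminus\{0\}$. The following extension of the Herman--Yoccoz theorem is recorded in K.~Khanin's ICM address \cite{Kha18}. It is also Question~1 in the list of B.~Fayad and R.~Krikorian \cite{FaKr18}.

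\begin{conjecture}[R.~Krikorian]\label{conj:K}
If a $C^\infty$ diffeomorphism of $\T^d$ is topologically conjugate to a Diophantine translation, then the conjugacy is of class $C^\infty$.
\end{conjecture}

Khanin proposed a version for arbitrary compact manifolds, in which the two conjugate diffeomorphisms are only asked to satisfy a lower bound on returns,
\begin{equation}\label{eq:Khanin}
\dist(f^t z,z)\geq\gamma t^{-\tau}\,,\quad\text{for all points } z \text{ and all integers } t\geq1\,.
\end{equation}
G.~Forni and A.~Kanigowski \cite[Th.~1.3]{FoKa21} disproved that version on $\T^2$. Their example is the product of a Diophantine rotation and an Arnol'd circle diffeomorphism with Liouville rotation number. Rigidity fails because of the Liouville factor, so Conjecture~\ref{conj:K} remained open. We show that rigidity also fails when there is no such factor.

\begin{theorem}\label{thm:torus}
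Let $d\geq2$ and let $\omega\in\R^d$ be any Diophantine vector. Every $C^1$ neighborhood of $R_\omega$ contains a volume-preserving $C^\infty$ diffeomorphism $f$ of $\T^d$ which is $C^0$ conjugate, but not $C^1$ conjugate, to $R_\omega$.

In fact, if $H$ is a homeomorphism such that $f=HR_\omega H^{-1}$, then neither $H$ nor $H^{-1}$ is H\"older continuous, with any exponent. Moreover,
\begin{equation}\label{eq:growth}
\limsup_{t\to+\infty}\frac{\log\Vert Df^t\Vert_{C^0}}{\log t}=+\infty\,.
\end{equation}
For $d\geq3$ the diffeomorphism $f$ also satisfies condition \eqref{eq:Khanin}.
\end{theorem}

Thus Conjecture~\ref{conj:K} is false in every dimension $d\geq2$, and no stronger arithmetic assumption on $\omega$ can repair it. The translation always satisfies \eqref{eq:Khanin}; for $d=2$ we do not claim that $f$ does. We also show that the topological class splits into many differentiable classes.

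\begin{theorem}\label{thm:continuum}
For every $d\geq2$ and every Diophantine $\omega\in\R^d$ there is a family $(f_\beta)_{\beta\in[0,1)}$ of diffeomorphisms as in Theorem~\ref{thm:torus}, no two of which are conjugate by a bi-H\"older homeomorphism.
\end{theorem}

The $C^1$ topology in Theorem~\ref{thm:torus} cannot be replaced by the $C^\infty$ topology. Indeed, by KAM theory, a diffeomorphism with Diophantine rotation vector $\omega$ which is close enough to $R_\omega$ in the $C^\infty$ topology is smoothly conjugate to it (see \cite{He79}, \cite{Kar16}). Non-linearizable diffeomorphisms of $\T^2$ with Diophantine rotation vector were known before. They include Herman's projective cocycles with positive Lyapunov exponent \cite{He83} and P.~McSwiggen's $C^{3-\varepsilon}$ maps with wandering domains \cite{McS93}. Those maps are not topologically conjugate to translations.

\medskip
Our construction takes place near a single orbit, so it applies to the disc as well. A {\it pseudo-rotation} of the closed unit disc is an orientation and area preserving diffeomorphism whose only periodic point is the origin. Herman asked whether a $C^\infty$ pseudo-rotation with Diophantine rotation number must be smoothly conjugate to a rotation (see \cite{He98} and \cite[\S3]{FaKr18}). This is true close to the rotation \cite{FaKr09}, while for every Liouville rotation number there are weakly mixing examples \cite{FS05}. For Diophantine rotation numbers, the closest examples we know of are those of Z.~Liu, J.~Wang and P.~Yu \cite{LWY26}, whose regularity is below $C^2$.

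\begin{theorem}\label{thm:disc}
For every Diophantine $\alpha\in\R$ there is a $C^\infty$ pseudo-rotation $f$ of the disc which is $C^0$ conjugate, but not $C^1$ conjugate, to the rotation of angle $2\pi\alpha$. It coincides with this rotation near the origin and near the boundary, it is a $C^\infty$ limit of smooth area-preserving conjugates of the rotation, and it satisfies \eqref{eq:growth}.
\end{theorem}

In the $C^\infty$ category this gives negative answers to Questions 6 and 7 of \cite{FaKr18}, and to the first part of Question 15. Finally, there is a version for flows.

\begin{theorem}\label{thm:flows}
Let $d\geq2$ and let $\omega\in\R^d$ be Diophantine. There is a $C^\infty$ flow on $\T^{d+1}$, preserving a smooth volume, which is $C^0$ conjugate, but not $C^1$ conjugate, to the linear flow of frequency $(\omega,1)$. The products of these two flows with any nilflow on a compact nilmanifold are again $C^0$ conjugate, but not $C^1$ conjugate.
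\end{theorem}

Forni and Kanigowski conjectured that Diophantine nilflows of step $2$, and in particular Heisenberg nilflows, are geometrically rigid \cite[Conj.~1.8]{FoKa21}. By Theorem~\ref{thm:flows} the step $2$ statement fails on the product of a Heisenberg nilmanifold with $\T^3$. Our results do not decide the case of the $3$-dimensional Heisenberg nilmanifolds themselves.

\medskip
Let us describe the mechanism. As in the method of Anosov and Katok \cite{AK70}, \cite{FaKa04}, the map $f$ is a limit of conjugates $f_n=H_nR_\omega H_n^{-1}$, with $H_n=H_{n-1}h_n$. In that method convergence comes from fast rational approximation of the frequency. Here $\omega$ is fixed, and convergence comes from the distortion of $H_{n-1}$.

Suppose that, near many points of an orbit segment, $H_{n-1}$ is a linear hyperbolic map with a large multiplier $\lambda$. Perturb $f_{n-1}$ at such a point by a shear of slope $A\lambda^{-2}$ at scale $\ell$. If $A$ and $\ell^{-1}$ are of size $\lambda^{o(1)}$, the perturbation is small in every $C^r$ norm. In the linearizing coordinates, however, it is a shear of slope $A$ at scale $\ell/\lambda$. A product of $2k$ such shears in alternating directions has multiplier about $A^{2k}$, which can be far larger than $\lambda$. The shears are periodic, so the new hyperbolic behavior appears at many points at once, and the step can be repeated along a longer orbit segment.

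The correction $h_n$ moves points by roughly $\ell/\lambda$. Uniform convergence of the conjugacies therefore needs a nearly sharp bound, of order $\lambda$, on the {\it global} Lipschitz constant of $H_{n-1}$. We obtain it by using maps whose derivative is largest at their linear saddles.

Related ideas appear elsewhere. Enlarging a small diffeomorphism by conjugation with a high power of another is a basic device in the study of distortion elements \cite{CF06}, \cite{Av08}. Inductions on finite-time hyperbolicity along return times are familiar for quasi-periodic cocycles \cite{You97}. Cascades in which each scale amplifies the next occur in the blow-up constructions of \cite{CM23}. No result of these papers is used in the proofs, which are self-contained.

\medskip
The plan is as follows. In \S\ref{sec:shears} we study products of shears of the plane and prove the estimates for one step. In \S\ref{sec:scales} we use the Diophantine condition to choose return times and scales. In \S\ref{sec:conj} we construct the conjugacies $H_n$. In \S\ref{sec:main} we pass to the limit and derive the theorems stated above.

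\section{Products of shears}\label{sec:shears}

In this section we work in the Euclidean plane. A {\it frame} is a positively oriented orthonormal basis. We write $B(\rho)$ for the closed disc of radius $\rho$ centered at $0$, and $\D(\rho)$ for the group of area-preserving $C^\infty$ diffeomorphisms of $\R^2$ supported in $B(\rho)$. The symbol $\Vert\cdot\Vert$ denotes the uniform norm, and derivatives are measured in the operator norm. The letters $C$ and $C_r$ denote constants $\geq 1$ which may change from line to line. In this section they depend only on two fixed functions $\varphi$ and $\chi$, and on $r$.

\subsection{Shears and their truncations}

Fix an odd function $\varphi\in C^\infty(\R)$, supported in $(-4,4)$, such that
$$
\varphi(x)=x\ \text{ for } |x|\leq1\,,\qquad|\varphi|\leq2\,,\qquad|\varphi'|\leq1\,.
$$
For $\sigma>0$ and $v\in\R$ with $|v|\geq8\sigma$, let
$$
\varphi_{\sigma,v}(x):=\sigma\sum_{j\in\Z}\varphi\Big(\frac{x-jv}{\sigma}\Big)\,.
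$$
The terms have disjoint supports. Hence $\varphi_{\sigma,v}$ is $v$-periodic, it equals $x$ for $|x|\leq\sigma$, and it satisfies $|\varphi_{\sigma,v}|\leq2\sigma$ and $|\varphi'_{\sigma,v}|\leq1$.

\begin{lemma}\label{lemma:cutoff}
Let $0<\ell\leq s$, $|v|\geq8\ell$ and $|\epsilon|\leq1/2$. Let $U$ be one of the shears
$$
(x,y)\mapsto(x,y+\epsilon\varphi_{\ell,v}(x))\,,\qquad(x,y)\mapsto(x+\epsilon\varphi_{\ell,v}(y),y)\,.
$$
There exists $p\in\D(3s)$ such that $p^{\pm1}=U^{\pm1}$ on $B(s)$ and
$$
\Vert D^r(p^{\pm1}-\Id)\Vert\leq C_r|\epsilon|\,\ell^{1-r}\,,\quad\text{for all } r\geq0\,.
$$
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the first shear. After conjugation by a homothety we may assume $\ell=1\leq s$. Since $\varphi$ is odd, $\varphi_{1,v}$ has a primitive $\Phi$ whose $C^r$ norms are bounded independently of $v$. Fix a smooth function $\chi$, equal to $1$ on $B(2)$ and supported in $B(3)$, and let $F(x,y)=\chi(x/s,y/s)\Phi(x)$.

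The divergence-free vector field $(-\partial_yF,\partial_xF)$ is supported in $B(3s)$, and its $C^r$ norms are bounded independently of $s$ and $v$. Its time-$\epsilon$ map $p$ therefore satisfies the stated bounds. On $B(2s)$ the field equals $(0,\varphi_{1,v}(x))$. Since $2|\epsilon|\leq s$, an orbit starting in $B(s)$ stays in $B(2s)$ for all times in $[-|\epsilon|,|\epsilon|]$. Hence $p^{\pm1}=U^{\pm1}$ on $B(s)$.
\end{proof}

\subsection{Model maps}

\begin{definition}\label{def:model}
Choose a frame, a scale $\sigma>0$, a slope $a\in\R$ with $A:=|a|\geq2$, and a period $u\in\R^2$ whose coordinates $v_1,v_2$ in the frame satisfy $|v_1|,|v_2|\geq8\sigma$. The associated model map is $S=W\circ V$ where, in the coordinates of the frame,
$$
V(x,y)=(x,y+a\varphi_{\sigma,v_1}(x))\,,\qquad W(x,y)=(x+a\varphi_{\sigma,v_2}(y),y)\,.
$$
\end{definition}

The map $S$ fixes the origin, and its derivative there is the symmetric matrix
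$$
M=\begin{pmatrix}1+a^2&a\\a&1\end{pmatrix}\,.
$$
Its eigenvalues are $\mu$ and $\mu^{-1}$, where
\begin{equation}\label{eq:mu}
A=\mu^{1/2}-\mu^{-1/2}\,,\qquad\mu\geq1+A^2\,.
\end{equation}
An {\it eigenframe} of $S$ is a frame in which $M$ becomes $\mathrm{diag}(\mu,\mu^{-1})$.

\begin{lemma}\label{lemma:model}
Every model map has the following properties.
\begin{enumerate}
\item[(i)] It commutes with the translation by $u$. Each of $V^{\pm1}$, $W^{\pm1}$ moves points by at most $2A\sigma$.
\item[(ii)] $\Vert DS^{\pm1}\Vert\leq\mu$ and $\Vert D^2S^{\pm1}\Vert\leq CA^3/\sigma$.
\item[(iii)] If $k\geq1$ and $|z|\leq\sigma\mu^{-k}$, then $S^{\pm k}z=M^{\pm k}z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) is immediate. At any point,
$$
DS=\begin{pmatrix}1+bc&c\\b&1\end{pmatrix}\quad\text{with } |b|,|c|\leq A\,.
$$
The moduli of these entries are at most the entries of the matrix $M$ with $a=A$, whose norm is $\mu$. Hence $\Vert DS\Vert\leq\mu$. A matrix in $SL(2,\R)$ has the same norm as its inverse, so $\Vert DS^{-1}\Vert\leq\mu$ as well. The bound on second derivatives follows from the chain rule, since the shears have first derivatives at most $1+A$ and second derivatives at most $CA/\sigma$.

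Finally, suppose that $z=(x,y)$ and $Mz$ both lie in $B(\sigma)$. Then $|x|\leq\sigma$ and $|y+ax|\leq\sigma$, so $Sz=Mz$. Item (iii) follows by applying this to consecutive points of the sequence $M^jz$, $|j|\leq k$.
\end{proof}

The sign of the slope will be used to keep the next period away from the axes.

\begin{lemma}\label{lemma:sign}
Given a frame, a number $A\geq2$ and a vector $w\neq0$, one can choose $a\in\{A,-A\}$ so that both coordinates of $w$ in an eigenframe have modulus at least $|w|/(2A)$.
\end{lemma}

\begin{proof}
For $a=\pm A$ the eigenlines of $M$ are the coordinate axes rotated by $\pm\theta$, where
$$
\theta=\tfrac12\arctan(2/A)\in[\pi/(4A),\pi/8]\,.
$$
The points $\theta$ and $-\theta$ are at distance $2\theta$ in $\R/\frac\pi2\Z$. The argument of $w$ is therefore at distance at least $\theta$ from one of them. For that sign, both coordinates have modulus at least $|w|\sin\theta\geq|w|/(2A)$.
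\end{proof}

\begin{lemma}\label{lemma:conjugation}
Let $S$ be a model map, $k\geq1$ and $\lambda=\mu^k$. Let $p$ be a compactly supported diffeomorphism, and let $\tilde p$ be either $S^{-k}pS^k$ or $S^kpS^{-k}$. Then
$$
\Vert\tilde p-\Id\Vert\leq\lambda\Vert p-\Id\Vert\,,\qquad
\Vert D\tilde p-I\Vert\leq\lambda^2\Big(\Vert Dp-I\Vert+\frac{CA}{\sigma}\Vert p-\Id\Vert\Big)\,.
$$
\end{lemma}

\begin{proof}
We use only Lemma~\ref{lemma:model}(ii), which is symmetric in $S$ and $S^{-1}$, so it is enough to treat the first case. Let $p_j=S^{-j}pS^j$. Since $S^{-1}$ is $\mu$-Lipschitz, $\Vert p_j-\Id\Vert\leq\mu^j\Vert p-\Id\Vert$. For $z'=Sz$ we have
$$
\begin{aligned}
Dp_{j+1}(z)-I={}&D(S^{-1})(p_jz')\,\big(Dp_j(z')-I\big)\,DS(z)\\
&+\big(D(S^{-1})(p_jz')-D(S^{-1})(z')\big)\,DS(z)\,.
\end{aligned}
$$
It follows that
$$
\Vert Dp_{j+1}-I\Vert\leq\mu^2\Vert Dp_j-I\Vert+CA^3\sigma^{-1}\mu^{j+1}\Vert p-\Id\Vert\,.
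$$
Divide by $\mu^{2j+2}$ and sum over $0\leq j<k$. The result follows because, by \eqref{eq:mu}, $\sum_{j\geq0}\mu^{-j-1}=(\mu-1)^{-1}\leq A^{-2}$.
\end{proof}

\subsection{From one model map to the next}

The following lemma produces the two shears of a new model map from very small diffeomorphisms, by conjugation with powers of a given model map.

\begin{lemma}\label{lemma:step}
Let $S$ be a model map, $k\geq1$ and $\lambda=\mu^k$. Let $S'=W'V'$ be a second model map, with scale $\sigma'$ and slope $a'=\pm A'$, whose frame is an eigenframe of $S$. Let $k'\geq1$ and assume that
\begin{equation}\label{eq:step}
A\leq A'\leq\lambda^2/2\,,\qquad16\,k'A'\lambda\sigma'\leq\sigma\,.
\end{equation}
Then there exist $p_+,p_-\in\D(3\sigma)$ such that, with
$$
P:=S^{-k}p_+S^k\,,\qquad Q:=S^kp_-S^{-k}\,,
$$
the following properties hold.
\begin{enumerate}
\item[(i)] For $p\in\{p_+,p_-\}$ and all $r\geq0$,
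$$
\Vert D^r(p^{\pm1}-\Id)\Vert\leq C_rA'\lambda^{-2}(\lambda\sigma')^{1-r}\,.
$$
\item[(ii)] The maps $P^{\pm1}$, $Q^{\pm1}$ belong to $\D(8kA\sigma)$. On the whole plane they are $CA'$-Lipschitz and move points by at most $CA'\sigma'$.
\item[(iii)] $(QP)^{\pm k'}=(S')^{\pm k'}$ on $B(\sigma/(4\lambda))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the frame of $S'$, in which $M^k=\mathrm{diag}(\lambda,\lambda^{-1})$. Let $v_1,v_2$ be the coordinates of the period of $S'$, and set $\ell=\lambda\sigma'$ and $\epsilon=a'\lambda^{-2}$. Since $\varphi_{\ell,\lambda v}(x)=\lambda\varphi_{\sigma',v}(x/\lambda)$, we have
$$
\begin{aligned}
M^kV'M^{-k}(x,y)&=(x,y+\epsilon\varphi_{\ell,\lambda v_1}(x))\,,\\
M^{-k}W'M^k(x,y)&=(x+\epsilon\varphi_{\ell,\lambda v_2}(y),y)\,.
\end{aligned}
$$
By \eqref{eq:step}, $|\epsilon|\leq1/2$ and $A\ell\leq\sigma$. Let $p_+$ and $p_-$ be the truncations of these two shears given by Lemma~\ref{lemma:cutoff} with $s=\sigma$. Then (i) holds.

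The maps $S^{\pm k}$ move points by at most $4kA\sigma$. Hence $P$ and $Q$ are supported in $B(3\sigma+4kA\sigma)\subset B(8kA\sigma)$. By Lemma~\ref{lemma:conjugation},
$$
\begin{aligned}
\Vert P^{\pm1}-\Id\Vert&\leq C\lambda|\epsilon|\ell=CA'\sigma'\,,\\
\Vert DP^{\pm1}-I\Vert&\leq C\lambda^2|\epsilon|(1+A\ell/\sigma)\leq2CA'\,,
\end{aligned}
$$
and the same bounds hold for $Q$. This proves (ii).

Let $|z|\leq\sigma/(2\lambda)$ and $z'=(V')^{\pm1}z$. Then $|z'|\leq\sigma/\lambda$ by \eqref{eq:step}. By Lemma~\ref{lemma:model}(iii), $S^kz=M^kz\in B(\sigma)$ and
$$
p_+^{\pm1}S^kz=M^k(V')^{\pm1}z=M^kz'=S^kz'\,.
$$
Thus $P^{\pm1}=(V')^{\pm1}$ on $B(\sigma/(2\lambda))$. In the same way $Q^{\pm1}=(W')^{\pm1}$ on this disc. A product of at most $2k'$ of the shears $(V')^{\pm1}$, $(W')^{\pm1}$ moves points by at most $4k'A'\sigma'\leq\sigma/(4\lambda)$, so it maps $B(\sigma/(4\lambda))$ into $B(\sigma/(2\lambda))$. This gives (iii).
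\end{proof}

\section{Return times and scales}\label{sec:scales}

In this section and the next we fix $\omega\in\R^2$ such that, for some $\gamma\in(0,1]$ and $\tau>0$,
\begin{equation}\label{eq:DC}
\Vert t\omega\Vert_\Z\geq\gamma t^{-\tau}\,,\quad\text{for all integers } t\geq1\,.
\end{equation}
This holds as soon as one coordinate of $\omega$ is Diophantine. We do not assume that $R_\omega$ is minimal. Let
$$
\psi(T):=\min_{1\leq t\leq T}\Vert t\omega\Vert_\Z\,.
$$
The open discs of radius $\psi(T)/2$ centered at $0,\omega,\dots,T\omega$ are embedded in $\T^2$ and pairwise disjoint. Comparing areas gives $\psi(T)\leq2T^{-1/2}$.

We need close returns which can be repeated $L$ times before a much closer return occurs.

\begin{lemma}\label{lemma:returns}
For all integers $L\geq2$ and $T\geq1$ there is an integer $q\geq1$ such that
$$
q\leq\gamma^{-1/\tau}T^2\,,\qquad\Vert q\omega\Vert_\Z\leq2T^{-1/2}\,,\qquad\psi(Lq)\geq L^{-2\tau}\Vert q\omega\Vert_\Z\,.
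$$
\end{lemma}

\begin{proof}
Suppose that $\psi(L^{i+1}T)<L^{-2\tau}\psi(L^iT)$ for all $0\leq i<j$. Then
$$
\gamma(L^jT)^{-\tau}\leq\psi(L^jT)\leq L^{-2\tau j}\,,
$$
so $L^j\leq\gamma^{-1/\tau}T$. Hence there is a least $j\geq0$ with $\psi(L^{j+1}T)\geq L^{-2\tau}\psi(L^jT)$, and it satisfies this bound. Choose $q\leq L^jT$ with $\Vert q\omega\Vert_\Z=\psi(L^jT)$. The three inequalities follow, since $\psi$ is non-increasing.
\end{proof}

Fix a parameter $\beta\in[0,1)$. It is needed only for Theorem~\ref{thm:continuum}; for the other results one can take $\beta=0$. From now on constants may depend on $\omega$ and $\beta$, and $\asymp$ means that, for large $n$, the ratio of the two sides is bounded above and below by positive constants. For $n\geq1$ let
$$
E_n:=n^\beta(n!)^2\,,\qquad k_n:=n^4\,,\qquad L_n:=8k_{n+1}\,.
$$
Note that $n^2\leq E_n/E_{n-1}\leq2n^2$ for $n\geq 2$. Let $q_n$ be given by Lemma~\ref{lemma:returns} with $L=L_n$ and $T=\lceil4e^{2E_n}\rceil$. Let $u_n\in\R^2$ be a shortest vector congruent to $q_n\omega$ modulo $\Z^2$, and set
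$$
\delta_n:=|u_n|\,,\qquad T_n:=L_nq_n\,.
$$
By Lemma~\ref{lemma:returns} and \eqref{eq:DC},
\begin{equation}\label{eq:returns}
\begin{gathered}
L_n^{-2\tau}\delta_n\leq\psi(T_n)\leq\delta_n\leq e^{-E_n}\,,\\
\log(1/\delta_n)\asymp\log q_n\asymp\log T_n\asymp E_n\,.
\end{gathered}
\end{equation}
The remaining parameters are defined by
$$
\begin{gathered}
\sigma_n:=\delta_n^{1+1/n}\,,\qquad\lambda_n:=\delta_{n+1}^{-1+1/(n+1)}\,,\qquad\mu_n:=\lambda_n^{1/k_n}\,,\\
A_n:=\mu_n^{1/2}-\mu_n^{-1/2}\,,\qquad\rho_n:=8k_nA_n\sigma_n\,.
\end{gathered}
$$
They satisfy the identities
\begin{equation}\label{eq:identities}
\lambda_{n-1}\delta_n=\delta_n^{1/n}\,,\qquad\lambda_{n-1}\sigma_n=\delta_n^{2/n}\,,
\end{equation}
and the estimates
\begin{equation}\label{eq:sizes}
\log(1/\sigma_n)\asymp E_n\,,\qquad\log\lambda_n\asymp E_{n+1}\,,\qquad\log A_n\asymp\frac{E_{n+1}}{n^4}\asymp E_{n-1}\,.
\end{equation}

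\begin{lemma}\label{lemma:scales}
For all sufficiently large $n$:
\begin{enumerate}
\item[(a)] $2\leq A_{n-1}\leq A_n\leq\lambda_{n-1}^2/2$, \ $T_{n-1}<q_n$ \ and \ $8k_n\lceil A_n^2\rceil\leq q_n$;
\item[(b)] $12\rho_n<\psi(T_n)$;
\item[(c)] $L_n\delta_n+\rho_n\leq\sigma_{n-1}/(4\lambda_{n-1})$.
\end{enumerate}
In addition, for every fixed $r\geq0$ and every fixed $C\geq1$, as $n\to\infty$:
\begin{enumerate}
\item[(d)] $A_n\lambda_{n-1}^{-2}(\lambda_{n-1}\sigma_n)^{1-r}=O(\delta_n)$;
\item[(e)] $\rho_n\prod_{j<n}\big(C^{2k_j}\lambda_j\big)=O(e^{-nE_{n-1}})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) follows from \eqref{eq:returns} and \eqref{eq:sizes}. Call a positive sequence $(c_n)$ {\it negligible} if $|\log c_n|=O(E_{n-1})$. Products and fixed powers of negligible sequences are negligible. By \eqref{eq:sizes}, the sequences
$$
k_n\,,\quad L_n\,,\quad A_n\,,\quad\sigma_{n-1}\,,\quad\prod_{j<n}C^{2k_j}\,,\quad\prod_{j\leq n-2}\lambda_j
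$$
are negligible. Since $\delta_n^{1/n}\leq e^{-nE_{n-1}}$, every negligible sequence satisfies $c_n\delta_n^{1/n}\to0$.

Now (b) holds because
$$
\rho_n/\psi(T_n)\leq8k_nA_nL_n^{2\tau}\delta_n^{1/n}\to0\,.
$$
In particular $\rho_n\leq\delta_n$ for large $n$. Then (c) holds because, by \eqref{eq:identities},
$$
\lambda_{n-1}(L_n\delta_n+\rho_n)/\sigma_{n-1}\leq2L_n\sigma_{n-1}^{-1}\delta_n^{1/n}\to0\,.
$$
The left side of (d) equals $A_n\delta_n^{2-2r/n}$, which is $O(\delta_n)$. The left side of (e) is a negligible sequence times $\lambda_{n-1}\sigma_n=\delta_n^{2/n}$, so it is $O(\delta_n^{1/n})$.
\end{proof}

\section{Construction of the conjugacies}\label{sec:conj}

In this section we construct the maps $H_n$ by induction. We write $R=R_\omega$. Let $N$ be any integer such that items (a)--(c) of Lemma~\ref{lemma:scales} hold for all $n\geq N$. The constants in this section depend neither on $n$ nor on $N$.

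For $n\geq N$ we choose a model map $S_n=W_nV_n$ with scale $\sigma_n$, period $u_n$ and slope $a_n=\pm A_n$, as follows. The frame of $S_N$ is one in which $u_N$ has two equal coordinates. Once the frame of $S_n$ is known, we choose the sign of $a_n$ by Lemma~\ref{lemma:sign} with $w=u_{n+1}$, and we take an eigenframe of $S_n$ as the frame of $S_{n+1}$. For every $n\geq N$, the coordinates of $u_n$ in the frame of $S_n$ then have modulus at least
$$
\frac{\delta_n}{2A_n}\geq\frac{12\rho_n}{2A_n}\geq8\sigma_n\,,
$$
as Definition~\ref{def:model} requires. By \eqref{eq:mu}, the largest eigenvalue of $DS_n(0)$ is $\mu_n$, and
\begin{equation}\label{eq:sharp}
A_n^{2k_n}\leq\mu_n^{k_n}=\lambda_n\,.
\end{equation}

\subsection{Towers and marked diffeomorphisms}

Let $g\in\D(\rho)$ with $\rho<1/2$, and let $t\in\Z$. We denote by $g[t]$ the diffeomorphism of $\T^2$ which maps $t\omega+z$ to $t\omega+g(z)$ for $z\in B(\rho)$, and which is the identity elsewhere.

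\begin{lemma}\label{lemma:tower}
Let $2\rho<\psi(T)$ and $w_1,\dots,w_T\in\D(\rho)$. Set $g_t=w_t\cdots w_1$, and assume that $g_T=\Id$. Then $h:=\prod_{t=1}^Tg_t[t]$ satisfies
$$
hRh^{-1}R^{-1}=\prod_{t=1}^Tw_t[t]\,.
$$
In both products the factors have pairwise disjoint supports.
\end{lemma}

\begin{proof}
The discs $t\omega+B(\rho)$, $1\leq t\leq T$, are pairwise disjoint. Let $g_0=\Id$. Since $Rg[t]R^{-1}=g[t+1]$ and $g_0=g_T=\Id$, we have $Rh^{-1}R^{-1}=\prod_{t=1}^Tg_{t-1}^{-1}[t]$. It remains to note that $g_tg_{t-1}^{-1}=w_t$.
\end{proof}

Given diffeomorphisms $P,Q$ and an integer $k\geq1$, let $\mathcal W_k(P,Q)$ be the following sequence of $8k$ letters:
$$
(P,Q)\ \ k\text{ times}\,,\quad\text{then}\quad(Q^{-1},P^{-1})\ \ 2k\text{ times}\,,\quad\text{then}\quad(P,Q)\ \ k\text{ times}\,.
$$
We form its partial products by composing each new letter on the left. After $2k$, $6k$ and $8k$ letters they are, respectively,
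\begin{equation}\label{eq:word}
(QP)^k\,,\qquad(QP)^{-k}\,,\qquad\Id\,.
\end{equation}
After cancellation, every partial product is a product of at most $2k$ letters.

\begin{definition}\label{def:marked}
Let $e_i=1,-1,0$ for $i\equiv1,2,0\pmod3$, respectively. An area-preserving $C^\infty$ diffeomorphism $H$ of $\T^2$ is $n$-marked if there are integers $1\leq t_1<t_2<\dots<t_{3L_n}\leq T_n$ such that
$$
H(t_i\omega+z)=t_i\omega+S_n^{e_ik_n}(z)\,,\quad\text{for all } z\in B(\rho_n)\text{ and } 1\leq i\leq3L_n\,.
$$
\end{definition}

\subsection{The first step}

\begin{lemma}\label{lemma:first}
There is an $N$-marked diffeomorphism $H_N$, supported in the disjoint discs $t\omega+B(6\rho_N)$, $1\leq t\leq T_N$, such that
$$
\Vert H_NRH_N^{-1}-R\Vert_{C^1}\leq C/A_N\,.
$$
\end{lemma}

\begin{proof}
Let $m=\lceil A_N^2\rceil$. The maps $V_N$ and $W_N$ are the $m$-th powers of two shears as in Lemma~\ref{lemma:cutoff}, with $\ell=\sigma_N$ and $\epsilon=a_N/m$. Let $P,Q\in\D(6\rho_N)$ be the truncations of these shears with $s=2\rho_N$. The maps $P^{\pm1}$, $Q^{\pm1}$ are within $C/A_N$ of the identity in the $C^1$ norm. A product of at most $2k_Nm$ of the two shears or their inverses moves points by at most $4k_NA_N\sigma_N=\rho_N/2$. Therefore
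$$
(Q^mP^m)^{\pm k_N}=S_N^{\pm k_N}\quad\text{on } B(\rho_N)\,.
$$

Write out $\mathcal W_{k_N}(P^m,Q^m)$ as a block of $8k_Nm$ letters $P^{\pm1}$, $Q^{\pm1}$, and repeat this block $L_N$ times. By Lemma~\ref{lemma:scales}(a) the resulting sequence has length at most $T_N$. Complete it with identities to a sequence $w_1,\dots,w_{T_N}$. By Lemma~\ref{lemma:scales}(b) we can apply Lemma~\ref{lemma:tower} with $\rho=6\rho_N$; let $H_N$ be the map it gives. By \eqref{eq:word}, each block provides three times as in Definition~\ref{def:marked}. The $C^1$ bound follows from the formula in Lemma~\ref{lemma:tower}, since the supports are disjoint.
\end{proof}

\subsection{The inductive step}

\begin{lemma}\label{lemma:induction}
Let $n>N$ and let $H_{n-1}$ be $(n-1)$-marked. There is an area-preserving $C^\infty$ diffeomorphism $h_n$, supported in the disjoint discs $t\omega+B(\rho_{n-1})$, $1\leq t\leq T_{n-1}$, with the following properties.
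\begin{enumerate}
\item[(i)] $\Vert h_n^{\pm1}-\Id\Vert\leq C\rho_n$ and $\Lip(h_n)\leq C^{2k_n}\lambda_n$.
\item[(ii)] The map $H_n:=H_{n-1}h_n$ satisfies
$$
H_nRH_n^{-1}=\Pi_n\circ H_{n-1}RH_{n-1}^{-1}\,,
$$
where $\Vert\Pi_n-\Id\Vert_{C^r}\leq C_r\delta_n$ for all $r\geq0$.
\item[(iii)] The map $H_n$ is $n$-marked.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lemma:step} to $(S,k)=(S_{n-1},k_{n-1})$ and $(S',k')=(S_n,k_n)$. Its hypotheses \eqref{eq:step} follow from Lemma~\ref{lemma:scales}(a) and (c), since $16k_nA_n\sigma_n=2\rho_n$. We obtain $p_\pm\in\D(3\sigma_{n-1})$ and $P,Q\in\D(\rho_{n-1})$.

Let $(t_i)$ be the marked times of $H_{n-1}$. They form $L_{n-1}=8k_n$ consecutive triples, one for each letter of $\mathcal W_{k_n}(P,Q)$. We place the $j$-th letter at time $t_{3j-2}$ if it is $P^{\pm1}$, and at time $t_{3j-1}$ if it is $Q^{\pm1}$. At all other times $t\leq T_{n-1}$ we place the identity. This defines $w_1,\dots,w_{T_{n-1}}\in\D(\rho_{n-1})$, whose product is the identity. Let $g_t$ and $h_n$ be given by Lemma~\ref{lemma:tower}.

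Each $g_t$ is a product of at most $2k_n$ of the maps $P^{\pm1}$, $Q^{\pm1}$. By Lemma~\ref{lemma:step}(ii) and \eqref{eq:sharp},
$$
\Vert g_t^{\pm1}-\Id\Vert\leq2k_nCA_n\sigma_n\leq C\rho_n\,,\qquad\Vert Dg_t\Vert\leq(CA_n)^{2k_n}\leq C^{2k_n}\lambda_n\,.
$$
The maps $g_t[t]$ have disjoint supports, so (i) follows.

By Lemma~\ref{lemma:tower}, the identity in (ii) holds with
$$
\Pi_n=H_{n-1}\,(h_nRh_n^{-1}R^{-1})\,H_{n-1}^{-1}=\prod_tH_{n-1}\,w_t[t]\,H_{n-1}^{-1}\,.
$$
Each factor depends only on the restriction of $H_{n-1}$ to the support of $w_t[t]$, which lies in $t\omega+B(\rho_{n-1})$. If $w_t=P^{\pm1}$, then on this disc $H_{n-1}$ is given by $S^k$, so the factor is
$$
(S^kP^{\pm1}S^{-k})[t]=p_+^{\pm1}[t]\,.
$$
If $w_t=Q^{\pm1}$, then $H_{n-1}$ is given by $S^{-k}$, and the factor is $p_-^{\pm1}[t]$. These factors have disjoint supports. The bound in (ii) now follows from Lemma~\ref{lemma:step}(i) and Lemma~\ref{lemma:scales}(d).

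To prove (iii), consider the times
$$
b_1:=t_{6k_n}\,,\qquad b_2:=t_{18k_n}\,,\qquad b_3:=t_{24k_n}\,.
$$
They end the triples numbered $2k_n$, $6k_n$ and $8k_n$. By \eqref{eq:word}, $g_{b_i}=(QP)^{e_ik_n}$ for $i=1,2,3$. The map $H_{n-1}$ is the identity on the disc $b_i\omega+B(\rho_{n-1})$, and $h_n$ preserves this disc. Hence Lemma~\ref{lemma:step}(iii) gives
$$
H_n(b_i\omega+z)=b_i\omega+S_n^{e_ik_n}(z)\,,\quad\text{for } |z|\leq\sigma_{n-1}/(4\lambda_{n-1})\,.
$$
By Lemma~\ref{lemma:scales}(c), this formula applies at $ju_n+z$ whenever $0\leq j<L_n$ and $z\in B(\rho_n)$. Since $S_n$ commutes with the translation by $u_n$, and $u_n\equiv q_n\omega$ modulo $\Z^2$, we obtain
$$
H_n\big((b_i+jq_n)\omega+z\big)=(b_i+jq_n)\omega+S_n^{e_ik_n}(z)\,,\quad\text{for } z\in B(\rho_n)\,.
$$
Finally $1\leq b_1<b_2<b_3\leq T_{n-1}<q_n$. The $3L_n$ times $b_i+jq_n$ therefore lie in $[1,T_n]$ and occur in the order required by Definition~\ref{def:marked}.
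\end{proof}

\section{Main results}\label{sec:main}

\subsection{The two-dimensional torus}

We now state and prove the precise result from which the theorems of the introduction follow. For a homeomorphism $f$ of a compact metric space, we denote the common modulus of continuity of its iterates by
$$
m_f(\epsilon):=\sup\{\dist(f^tz,f^tz')\;:\;t\in\Z\,,\ \dist(z,z')\leq\epsilon\}\,.
$$

\begin{theorem}\label{thm:precise}
Let $\omega\in\R^2$ satisfy \eqref{eq:DC}, and let $K\subset\T^2$ be the closure of $\Z\omega$. Let $\varepsilon>0$, $\beta\in[0,1)$ and $E_n=n^\beta(n!)^2$. There is a sequence of area-preserving $C^\infty$ diffeomorphisms $H_n$ of $\T^2$, equal to the identity outside the $\varepsilon$-neighborhood of $K$, with the following properties.
\begin{enumerate}
\item[(i)] The maps $H_n$ converge uniformly to an area-preserving homeomorphism $H$.
\item[(ii)] The maps $f_n=H_nR_\omega H_n^{-1}$ converge in the $C^\infty$ topology to $f=HR_\omega H^{-1}$. The limit is an area-preserving $C^\infty$ diffeomorphism, and $\Vert f-R_\omega\Vert_{C^1}<\varepsilon$.
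\item[(iii)] Neither $H$ nor $H^{-1}$ is H\"older continuous, and $f$ satisfies \eqref{eq:growth}.
\item[(iv)] For every sufficiently small $c>0$ and all large $n$,
$$
m_f(e^{-cE_{n+1}})\geq e^{-E_n/c}\,,\qquad m_f(e^{-E_{n+1}/c})\leq e^{-cnE_n}\,.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(H_n)_{n\geq N}$ be given by Lemmas~\ref{lemma:first} and~\ref{lemma:induction}. Since $\rho_n\to0$, the condition on supports holds if $N$ is large.

\smallskip
{\it Convergence of the diffeomorphisms.} Write $\Pi_n=\Id+\xi_n$, so that
$$
f_n-f_{n-1}=\xi_n\circ f_{n-1}\,,\qquad\Vert\xi_n\Vert_{C^r}\leq C_r\delta_n\,.
$$
Since $\sum\delta_n<\infty$, the sequence $(f_n)$ converges uniformly. Let $r\geq1$, and assume that the derivatives of the maps $f_n$ of orders $1,\dots,r-1$ are bounded uniformly in $n$. By the chain rule there is a constant $K_r$ such that
$$
\Vert D^rf_n-D^rf_{n-1}\Vert\leq K_r\delta_n\,(1+\Vert D^rf_{n-1}\Vert)\,.
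$$
The product $\prod(1+K_r\delta_n)$ converges, so $(D^rf_n)$ is bounded, and then Cauchy. By induction on $r$, $(f_n)$ converges in the $C^\infty$ topology to a map $f$ with Jacobian~$1$. The constant $K_1$ does not depend on $N$. Together with Lemma~\ref{lemma:first} this gives
$$
\Vert f-R\Vert_{C^1}\leq C\Big(A_N^{-1}+\sum_{n>N}\delta_n\Big)\,,
$$
which is less than $\varepsilon$ for large $N$. We now fix such an $N$; the implied constants below may depend on it.

\smallskip
{\it Convergence of the conjugacies.} With the constant $C$ of Lemma~\ref{lemma:induction}(i), let
$$
\Lambda_n:=\Lip(H_N)\prod_{N<j\leq n}\big(C^{2k_j}\lambda_j\big)\,,\qquad\eta_n:=C\sum_{j>n}\Lambda_{j-1}\rho_j\,.
$$
The sequence $\Lambda_n\geq1$ is increasing, and $\Lip(H_n)\leq\Lambda_n$. Since $H_n$ preserves area, we also have $\Lip(H_n^{-1})\leq\Lambda_n$. By Lemma~\ref{lemma:scales}(e) and \eqref{eq:sizes},
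\begin{equation}\label{eq:eta}
\eta_n=O(e^{-nE_n})=o(\sigma_n)\,,\qquad\log\Lambda_n=O(E_{n+1})\,.
\end{equation}
Let $d_0$ denote the uniform distance. From $H_j=H_{j-1}h_j$ and $H_j^{-1}=h_j^{-1}H_{j-1}^{-1}$ we get
$$
d_0(H_j,H_{j-1})\leq C\Lambda_{j-1}\rho_j\,,\qquad d_0(H_j^{-1},H_{j-1}^{-1})\leq C\rho_j\,.
$$
Thus both $(H_n)$ and $(H_n^{-1})$ converge uniformly. Their limits are mutually inverse area-preserving homeomorphisms $H$ and $H^{-1}$, and $f=HRH^{-1}$. In particular the local diffeomorphism $f$ is bijective. This proves (i) and (ii).

Summing the above bounds gives
\begin{equation}\label{eq:tails}
d_0(H,H_n)\leq\eta_n\,,\qquad d_0(H^{-1},H_n^{-1})\leq\eta_n/\Lambda_n\,.
\end{equation}
Since $R$ is an isometry, it follows that for all $t\in\Z$
\begin{equation}\label{eq:iterates}
d_0(f^t,f_n^t)\leq d_0(H,H_n)+\Lambda_n\,d_0(H^{-1},H_n^{-1})\leq2\eta_n\,.
\end{equation}

\smallskip
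{\it Lack of regularity.} Let $(t_i)$ be the marked times of $H_n$, and let $s_n=t_4-t_3\in[1,T_n]$. Let $z_n$ be an expanding eigenvector of $DS_n(0)$ of length $\sigma_n/\lambda_n$. By Lemma~\ref{lemma:model}(iii), $S_n^{k_n}(z)=\lambda_nz$ for $z\in\{0,z_n\}$. Since $\sigma_n\leq\rho_n$, Definition~\ref{def:marked} gives, for these two values of $z$,
$$
\begin{aligned}
H_n(t_1\omega+z)&=t_1\omega+\lambda_nz\,,\\
H_n^{-1}(t_2\omega+z)&=t_2\omega+\lambda_nz\,,\\
f_n^{s_n}(t_3\omega+z)&=t_4\omega+\lambda_nz\,.
\end{aligned}
$$
By \eqref{eq:eta}, \eqref{eq:tails} and \eqref{eq:iterates}, for large $n$ each of the maps $H$, $H^{-1}$ and $f^{s_n}$ sends some pair of points at distance $\sigma_n/\lambda_n$ to a pair at distance at least $\sigma_n/2$.

By \eqref{eq:sizes} we have $\log(1/\sigma_n)=o(\log\lambda_n)$, so neither $H$ nor $H^{-1}$ is H\"older continuous. Also $\Vert Df^{s_n}\Vert\geq\lambda_n/2$, which forces $s_n\to\infty$, while $\log s_n\leq\log T_n=o(\log\lambda_n)$. This proves (iii).

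We have just seen that $m_f(\sigma_n/\lambda_n)\geq\sigma_n/2$. By \eqref{eq:sizes} this gives the first inequality in (iv). The iterates of $f_n$ are $\Lambda_n^2$-Lipschitz, so \eqref{eq:iterates} gives $m_f(\epsilon)\leq\Lambda_n^2\epsilon+4\eta_n$ for all $\epsilon>0$. By \eqref{eq:eta} this gives the second inequality.
\end{proof}

\subsection{Diophantine translations}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Write $\omega=(\omega',\omega'')\in\R^2\times\R^{d-2}$. Every coordinate of $\omega$ is Diophantine, so $\omega'$ satisfies \eqref{eq:DC}. Let $f'$ and $H'$ be given by Theorem~\ref{thm:precise} for $\omega'$, and set
$$
f:=f'\times R_{\omega''}\,,\qquad H:=H'\times\Id\,.
$$
Then $f=HR_\omega H^{-1}$ is a volume-preserving $C^\infty$ diffeomorphism, as close to $R_\omega$ in the $C^1$ topology as we wish. It satisfies \eqref{eq:growth}, and neither $H$ nor $H^{-1}$ is H\"older continuous.

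If $\tilde H$ is another conjugacy, then $H^{-1}\tilde H$ commutes with $R_\omega$. Since $\Z\omega$ is dense in $\T^d$, it commutes with all translations, so it is a translation. Hence neither $\tilde H$ nor $\tilde H^{-1}$ is H\"older continuous. Finally, if $d\geq3$, then $\dist(f^tz,z)\geq\Vert t\omega_3\Vert_\Z$, which gives \eqref{eq:Khanin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:continuum}]
Let $f_\beta$ be the map just constructed with parameter $\beta$. We give $\T^2\times\T^{d-2}$ the maximum of the two distances. Then $f_\beta$ satisfies the inequalities of Theorem~\ref{thm:precise}(iv).

Let $0\leq\beta<\beta'<1$, with associated sequences $E_n$ and $E_n'=n^{\beta'-\beta}E_n$, and choose $c>0$ valid for both maps. Suppose that $f_\beta$ and $f_{\beta'}$ are conjugate by a homeomorphism which is $\kappa$-H\"older together with its inverse. Then, for some constant $C$,
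$$
m_{f_{\beta'}}(\epsilon)\leq C\,m_{f_\beta}(C\epsilon^\kappa)^\kappa\,,\quad\text{for all }\epsilon>0\,.
$$
Take $\epsilon=e^{-cE'_{n+1}}$. Since $E_{n+1}=o(E'_{n+1})$, we have $C\epsilon^\kappa\leq e^{-E_{n+1}/c}$ for large $n$. Hence
$$
e^{-E_n'/c}\leq Ce^{-\kappa cnE_n}\,,\quad\text{for all large } n\,.
$$
This is impossible, because $E_n'=o(nE_n)$.
\end{proof}

\subsection{Pseudo-rotations and flows}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Apply Theorem~\ref{thm:precise} to $\omega=(\alpha,0)$ with $\varepsilon=1/4$. Here $K=\T\times\{0\}$, so the maps $H_n$ and $H$ are the identity outside the annulus $\T\times[-1/4,1/4]$. The map
$$
(x,y)\mapsto\sqrt{y+1/2}\;e^{2\pi ix}
$$
is a diffeomorphism with constant Jacobian from $\T\times(-1/2,1/2)$ onto the punctured open unit disc. It conjugates $R_\omega$ to the rotation of angle $2\pi\alpha$.

Transport $H_n$, $H$, $f_n$ and $f$ to the disc by this map. Near the origin and the boundary the first two are the identity and the last two are the rotation, so they all extend to the closed disc. The limit $f$ is topologically conjugate to the rotation by a map fixing the origin, so it is a pseudo-rotation. The change of coordinates is bi-Lipschitz on the invariant annulus $\T\times[-1/4,1/4]$, so \eqref{eq:growth} still holds. This excludes a $C^1$ conjugacy to a rotation, which would make $\Vert Df^t\Vert$ bounded.
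\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flows}]
Let $f=HR_\omega H^{-1}$ be given by Theorem~\ref{thm:torus}, so close to $R_\omega$ in the $C^1$ topology that it is smoothly isotopic to the identity. Its mapping torus is then diffeomorphic to $\T^{d+1}$. The suspension flow with constant roof $1$ is of class $C^\infty$ and preserves a smooth volume. The map $(z,s)\mapsto(Hz,s)$ conjugates the suspension of $R_\omega$, which is the linear flow of frequency $(\omega,1)$, to this flow.

By \eqref{eq:growth}, the derivatives of the suspension flow of $f$ admit no polynomial bound in time. The same holds for its product with any smooth flow. On the other hand, the linear flow and its products with nilflows are nilflows. In an invariant frame, the derivative at time $t$ of a nilflow with generator $X$ is $\exp(-t\,\mathrm{ad}X)$, which is a polynomial in $t$. A $C^1$ conjugacy between flows on compact manifolds preserves polynomial bounds, so no such conjugacy exists.
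\end{proof}

The construction relies on compactly supported perturbations, and the conjugacies it produces are not H\"older continuous. It therefore leaves the following open.

\begin{question}
Does Conjecture~\ref{conj:K} hold for real-analytic diffeomorphisms? Does it hold for $C^\infty$ diffeomorphisms when the conjugacy is assumed to be bi-H\"older, or a $C^1$ diffeomorphism?
\end{question}

\end{document}
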